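\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\MM}{\mathrm{MM}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{\bf When Are Majorizing Measures Necessary?\\ Sharp Thresholds for Processes with $L^p$ Increments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the subsets of Euclidean space on which the majorizing measure bound for processes with $\E|Z_s-Z_t|^p\le d(s,t)^p$, $p>1$, can be reversed. The bound is sharp up to a constant on all subsets of $X$ if and only if $p$ exceeds the largest dimension of a cylinder that $X$ approximately contains. The same criterion holds for every doubling subset of a uniformly convex Banach space. On an arbitrary doubling metric space, we prove that majorizing measures are necessary for sample boundedness once $p$ exceeds a dimension defined by geodesics. On a compact Ahlfors $Q$-regular space, the bound is sharp in the same sense at the critical exponent $p=Q$ if and only if the Ahlfors regular conformal dimension is less than $Q$. We apply the results to the Sierpi\'nski gasket and carpet.
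\end{abstract}

\section{Introduction}

\textbf{Increment conditions.} Many maximal inequalities start from a moment bound
\begin{align}\label{eq:incr}
\E|Z_s-Z_t|^p\le d(s,t)^p,\qquad s,t\in T,
\end{align}
for a process indexed by a metric space $(T,d)$. Kolmogorov's chaining argument turns \eqref{eq:incr} into a bound on the sample paths. \citet{pisier} gave a version in terms of covering numbers, and \citet{tal90} and \citet{bed06a} a finer one in terms of measures. The latter says that every separable process satisfying \eqref{eq:incr} is sample bounded if $T$ carries a \emph{majorizing measure}, that is, a probability measure $m$ with
$$
\sup_{t\in T}\int_0^{\diam T}m(B(t,\varepsilon))^{-1/p}\,d\varepsilon<\infty .
$$

\medskip\noindent
\textbf{The necessity problem.} For Gaussian processes the analogous condition is also necessary, whatever the index set \citep{tal87}. For the class \eqref{eq:incr} this depends on the space. \citet{tal90} asked when all processes satisfying an Orlicz increment condition are bounded. Majorizing measures give the answer on ultrametric spaces and for rapidly growing Young functions, but not on Euclidean balls; see also \citet[Chapter 16]{tal21}. \citet{bed06b} treated balls in $\R^n$ and recorded the general question as open. \citet{pasz} proved necessity for processes with orthogonal increments, which characterizes the coefficients of almost everywhere convergent orthogonal series. \citet{bed10} proved it whenever $d^a$ is a metric for some $a>1$. This last hypothesis rules out every set that contains a line segment. To our knowledge, the spaces on which majorizing measures give the right answer have not been identified, even among planar sets.

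\medskip\noindent
\textbf{Our setup.} We fix a space $X$ and ask whether the majorizing measure bound is two-sided, with one constant, on all subsets $T$ of $X$. We answer this for every $p>1$ and every $X\subset\R^n$. More generally, $X$ may be any doubling subset of a uniformly convex Banach space. This includes every doubling metric of the form $\|Z_s-Z_t\|_p$. The only obstruction is a family of parallel segments of dimension at least $p$. For doubling spaces without such an embedding we prove a sufficient condition, and we settle the critical exponent on all compact Ahlfors regular spaces.

\medskip\noindent
\textbf{Ideas and related work.} Our lower bound is a sum of bump functions around a random point, as in \citet{tal90} and \citet{bed10}. The law of that point is chosen by a convexity argument going back to Fernique (see \citealp{bed12}). The difficulty is that the slopes of bumps of different sizes add up. We use a supermartingale to construct bumps that are almost flat outside a set of small dimension, and then select among them greedily. These bumps are quantitative relatives of the width functions of \citet{acp} and the perturbations of \citet{bate}. In the other direction, we improve on ordinary chaining by moving along curves whose increments serve all scales at once. That thick curve families in $\R^n$ force a product structure was shown, in a different form, by \citet{de}. The link with conformal dimension rests on a theorem of \citet{kl}.

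\section{Mathematical framework}

Let $(X,d)$ be a metric space. Balls $B(x,r)$ are closed and are taken in $X$. A set is \emph{$r$-separated} if its points are at distances greater than $r$, and an \emph{$r$-net} is a maximal $r$-separated subset. Throughout, $1<p<\infty$ and $p'=p/(p-1)$.

A \emph{Young function} is a convex, strictly increasing $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$ and $\Phi(1)=1$. Its norm is $\|\xi\|_\Phi=\inf\{c>0:\E\Phi(|\xi|/c)\le1\}$. A process on $T\subset X$ is \emph{admissible} if $\|Z_s-Z_t\|_\Phi\le d(s,t)$ for all $s,t\in T$. For finite and for compact $T$, respectively, put
$$
S_\Phi(T)=\sup_{Z}\,\E\max_{s,t\in T}|Z_s-Z_t|,\qquad
M_\Phi(T)=\inf_m\,\sup_{t\in T}\int_0^{\diam T}\Phi^{-1}\Big(\frac1{m(B(t,\varepsilon))}\Big)d\varepsilon ,
$$
where $Z$ runs over admissible processes and $m$ over probability measures on $T$. By Theorem~1.1 of \citet{bed06a}, every separable admissible process satisfies
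\begin{align}\label{eq:bednorz}
\E\sup_{s,t\in T}|Z_s-Z_t|\le32\,M_\Phi(T).
\end{align}
We say that $X$ has property $\MM(\Phi)$ if the reverse inequality holds, that is, if for some $C<\infty$,
\begin{align}\label{eq:MM}
M_\Phi(T)\le C\,S_\Phi(T)\qquad\text{for all finite }T\subset X .
\end{align}
For $\Phi(x)=x^p$ we write $S_p$, $M_p$ and $\MM(p)$. Three notions of dimension appear in our results.

\medskip\noindent
\textbf{Geodesic dimension.} An \emph{$(n,s)$-geodesic} is a sequence $x_1,\dots,x_n\in X$ with
$$
\big|\,d(x_i,x_j)-|i-j|s\,\big|\le3s\qquad\text{for all }i,j.
$$
Let $H(n)$ be the infimum of all $h\ge0$ with the following property. For every $x\in X$ and $s>0$ there is a probability measure $\pi$ on $X$ such that every $(n,s)$-geodesic in $B(x,3ns)$ satisfies
\begin{align}\label{eq:H}
\frac1n\sum_{i=1}^n\log\frac1{\pi(B(x_i,s))}\le h .
\end{align}
We set $D(X)=\liminf_{n\to\infty}H(n)/\log n$.

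\medskip\noindent
\textbf{Cylinder dimension.} Suppose that $X$ lies in a normed space. For $0<\varepsilon<1$, let $N(\varepsilon)$ be the largest cardinality, over all $x\in X$ and $r>0$, of an $\varepsilon r$-separated set $A\subset B(x,r)$ for which there is a unit vector $e$ with
$$
\dist(y+te,X)\le\varepsilon r\qquad\text{for all }y\in A,\ 0\le t\le r .
$$
Thus $A$ can slide through a distance $r$ while staying near $X$. We set
$$
\Delta(X)=\liminf_{\varepsilon\to0}\frac{\log N(\varepsilon)}{\log(1/\varepsilon)},\qquad\text{with }\log0=-\infty .
$$

\medskip\noindent
\textbf{Conformal dimension.} A space is \emph{Ahlfors $Q$-regular} if it carries a Borel measure $\lambda$ with $\lambda(B(x,r))\asymp r^Q$ for $0<r\le\diam X$. A homeomorphism $f:(X,d)\to(X',d')$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$,
$$
d(x,y)\le t\,d(x,z)\quad\Longrightarrow\quad d'(f(x),f(y))\le\eta(t)\,d'(f(x),f(z)).
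$$
The \emph{Ahlfors regular conformal dimension} of $X$ is the infimum of all $Q_1$ such that $X$ has a $Q_1$-regular quasisymmetric image. See \citet{hei} for background.

\section{Theoretical contributions}

We work with the following assumptions.
\begin{itemize}
\item[(A1)] (Doubling) Every ball in $X$ is covered by a bounded number of balls of half the radius.
\item[(A2)] (Growth) $\Phi$ is a Young function and $\Phi(x)/x^p$ is nondecreasing.
\item[(A3)] (Convexity) $X$ is a subset of a uniformly convex Banach space.
\end{itemize}
Every subset of $\R^n$ satisfies (A1) and (A3), and $\Phi(x)=x^p$ satisfies (A2). Our first result needs no ambient space.

\begin{theorem}\label{thm:general}
Suppose that (A1) and (A2) hold and that $p>D(X)$. Then $X$ has property $\MM(\Phi)$, with a constant that depends only on $X$ and $p$.
\end{theorem}

If $d^a$ is a metric for some $a>1$, there are no $(n,s)$-geodesics for large $n$, so $D(X)=0$. Under (A1) and (A2), Theorem~\ref{thm:general} therefore contains the theorem of \citet{bed10}. It also gives a criterion for sample boundedness.

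\begin{corollary}\label{cor:bounded}
Under the assumptions of Theorem~\ref{thm:general}, let $T\subset X$ be compact. All separable admissible processes on $T$ are almost surely bounded if and only if $M_\Phi(T)<\infty$. If $M_\Phi(T)=\infty$, one of them is almost surely unbounded.
\end{corollary}

Our main result gives the exact range of exponents, including the endpoint.

\begin{theorem}\label{thm:main}
Under (A1) and (A3), the following are equivalent for $1<p<\infty$.
\begin{itemize}
\item[(i)] $X$ has property $\MM(p)$.
\item[(ii)] $X$ has property $\MM(\Phi)$, with one constant, for all $\Phi$ satisfying (A2).
\item[(iii)] $p>\Delta(X)$.
\item[(iv)] $N(\varepsilon)<\varepsilon^{-p}$ for at least one $\varepsilon\in(0,1)$.
\end{itemize}
In this case $p>D(X)$, so Corollary~\ref{cor:bounded} applies.
\end{theorem}

In particular, the exponents for which $\MM(p)$ holds form an open half-line.

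On a $Q$-regular space, $\MM(p)$ is trivial for $p>Q$, since then $M_p(T)\lesssim\diam T\le S_p(T)$. At $p=Q$, chaining on an $h$-net gives a bound of order $\log(1/h)$. The next result decides this critical case without (A3).

\begin{theorem}\label{thm:conformal}
Let $X$ be a compact Ahlfors $Q$-regular space with $Q>1$. Then $X$ has property $\MM(Q)$ if and only if its Ahlfors regular conformal dimension is less than $Q$.
\end{theorem}

\section{Application to fractal index sets}

\subsection{Cubes and cylinders}
If $Y\subset\R^{n-1}$ is compact and $s$-regular, then $X=[0,1]\times Y$ has $N(\varepsilon)\asymp\varepsilon^{-1-s}$. Hence $\MM(p)$ holds only in the trivial range $p>1+s$. In particular, it holds in $[0,1]^n$, $n\ge2$, exactly when $p>n$.

\subsection{The Sierpi\'nski gasket}
Consider a segment of length $r$ within $\varepsilon r$ of the gasket, with $\varepsilon$ small, and the generation of triangles with side in $[r/8,r/4)$. The $\varepsilon r$-neighborhoods of these triangles overlap only within $O(\varepsilon r)$ of their vertices. Neither outer third of the segment fits in one neighborhood, so each passes within $O(\varepsilon r)$ of a vertex. The segment therefore lies within $O(\varepsilon r)$ of a line through two nearby vertices. Only boundedly many such lines are relevant to a given ball of radius $r$. Hence $N(\varepsilon)\asymp1/\varepsilon$ and $\Delta=1$.

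It follows that majorizing measures characterize sample boundedness on all compact subsets of the gasket, for every $p>1$. A cylinder of the same dimension $Q=\log3/\log2$ has covering numbers of the same order, yet it fails $\MM(p)$ for all $1<p\le Q$.

\subsection{The Sierpi\'nski carpet}
The carpet is $Q$-regular with $Q=\log8/\log3$, and its Ahlfors regular conformal dimension is less than $Q$ \citep{kl}. By Theorem~\ref{thm:conformal}, its $h$-nets satisfy $S_Q\asymp\log(1/h)$. By Theorem~\ref{thm:main}, $\MM(p)$ persists for $p$ slightly below $Q$. It fails for $p\le\log6/\log3$, because the carpet contains the product of $[0,1]$ with the Cantor set.

\section{Conclusion and outlook}

For $L^p$ increments, we have identified all Euclidean sets, and all doubling subsets of uniformly convex spaces, on which the majorizing measure bound is two-sided. Three matters lie outside these results. We do not treat spaces that fail (A1), an assumption that \citet{bed10} does not need. Without (A3), we prove the converse of Theorem~\ref{thm:general} only at the critical exponent of a regular space. Finally, when $p\le\Delta(X)$ we show that \eqref{eq:MM} fails, but we do not compute $S_p(T)$ for each subset $T$.

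\appendix
\section{Technical proofs}

\subsection{Definitions and auxiliary results}

We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on $X$, $p$ and parameters fixed in terms of them. For $B=B(x,r)$ we write $r_B=r$ and $cB=B(x,cr)$. The Lipschitz constant of $f$ on $B$ is $\Lip(f;B)$. By (A1) there is $\kappa$ such that an $r$-separated set of diameter at most $R$, where $R\ge r$, has $\lesssim(R/r)^\kappa$ points. In particular, balls of radius $Cr$ around $r$-separated points have bounded overlap.

Both $S_p$ and $M_p$ are monotone and homogeneous in the metric. To disprove $\MM(p)$, it therefore suffices to find finite spaces with $M_p/S_p\to\infty$ that embed in $X$, after rescaling, with bounded bi-Lipschitz constants.

Put $\psi(x)=x\Phi^{-1}(1/x)$ and $\psi(0)=0$. This function is nondecreasing and concave, hence subadditive. Under (A2) it is continuous and
\begin{align}\label{eq:psi}
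\psi(x/a)\le a^{-1/p'}\psi(x),\qquad a\ge1 .
\end{align}
For $\Phi(x)=x^p$ we have $\psi(x)=x^{1/p'}$.

Let $T$ be finite with at least two points. For each integer $k$ with $2^k\le\diam T$, choose a $2^k$-net of $T$ and take the balls of radius $2^k$ around its points. Let $\cB$ be the family of all these balls, indexed by center and radius. For a probability measure $\mu$ on $T$, set
$$
b(B)=r_B\,\psi(\mu(B)),\qquad F(\mu)=\sum_{B\in\cB}b(B).
$$
Call $B$ \emph{good} for $\mu$ if $0<\mu(5B)\le A_0\,\mu(B)$.

\begin{lemma}\label{lem:F}
Assume (A1) and (A2), and let the constant $A_0$ be large enough.
\begin{itemize}
\item[(a)] For every $\mu$, the good balls contribute at least half of $F(\mu)$.
\item[(b)] If $\mu$ maximizes $F$, then $\sum_{B\ni t}r_B\Phi^{-1}(1/\mu(B))\le p'F(\mu)$ for all $t\in T$, and $M_\Phi(T)\le2p'F(\mu)$.
\item[(c)] For every $\mu$, $F(\mu)\lesssim M_\Phi(T)$.
\end{itemize}
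The constants depend only on $p$ and the doubling constant.
\end{lemma}

\begin{proof}
\textit{Item (a).} Sum over the balls of one radius. By \eqref{eq:psi}, subadditivity and (A1),
$$
\sum_{B\text{ not good}}\psi(\mu(B))\le A_0^{-1/p'}\sum_B\psi(\mu(5B))\le CA_0^{-1/p'}\sum_B\psi(\mu(B)).
$$

\textit{Item (b).} Compare $\mu$ with $(1-\varepsilon)\mu+\varepsilon\delta_t$. Since $\psi((1-\varepsilon)x)\ge(1-\varepsilon)\psi(x)$, maximality gives
$$
\sum_{B\ni t}r_B\big[\psi(\mu(B)+\varepsilon)-\psi(\mu(B))\big]\le\frac{\varepsilon}{1-\varepsilon}F(\mu).
$$
By \eqref{eq:psi}, the right derivative of $\psi$ at $x$ is at least $\Phi^{-1}(1/x)/p'$, and it is infinite at $0$. Dividing by $\varepsilon$ and using Fatou's lemma proves the first claim. The second follows because $B(t,2^{k+1})$ contains a ball of $\cB$ of radius $2^k$ that contains $t$.

\textit{Item (c).} Let $m$ be a probability measure on $T$ and $\sigma=(\mu+m)/2$. If $B$ is good for $\sigma$ and $t\in B$, then $\sigma(B)\ge m(B(t,r_B))/(2A_0)$. By (a) and bounded overlap,
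$$
F(\mu)\le2F(\sigma)\lesssim\int\sum_{2^k\le\diam T}2^k\,\Phi^{-1}\Big(\frac1{m(B(t,2^k))}\Big)\,\sigma(dt).
$$
The integrand is at most twice the integral in the definition of $M_\Phi(T)$.
\end{proof}

The following known results are used only for Theorem~\ref{thm:conformal}. A \emph{weak tangent} of $X$ is a complete pointed Gromov--Hausdorff limit of rescaled copies of $X$. Its finite subsets embed in $X$, after rescaling, with bi-Lipschitz constant $2$. If $X$ is $Q$-regular, so are its weak tangents. The \emph{$Q$-modulus} of a curve family is the infimum of $\int\rho^Q\,d\lambda$ over Borel $\rho\ge0$ with $\int_\gamma\rho\,ds\ge1$ for every rectifiable $\gamma$ in the family.

\begin{lemma}\label{lem:cited}\leavevmode
\begin{itemize}
\item[(a)] (\citealp{kl}; in this form in \citealp{bk}) If a complete $Q$-regular space, $Q>1$, has Ahlfors regular conformal dimension $Q$, then some weak tangent carries a family of nonconstant curves of positive $Q$-modulus.
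\item[(b)] \citep{ln} A $1$-Lipschitz map from a doubling subset of a metric space into a Banach space has a $C$-Lipschitz extension to the whole space, where $C$ depends only on the doubling constant.
\item[(c)] \citep{kir} If $\gamma$ is a Lipschitz curve, then for almost every $u$ there is a number $|\gamma'|(u)$ such that $d(\gamma(u+v),\gamma(u+v'))=|\gamma'|(u)\,|v-v'|+o(|v|+|v'|)$. The integral of $|\gamma'|$ is the length of $\gamma$.
\item[(d)] \citep{krs} A doubling space has nested Borel partitions, one for each $k\in\mathbb Z$, whose cells contain a ball of radius $c8^{-k}$ and have diameter at most $C8^{-k}$.
\end{itemize}
\end{lemma}

\subsection{Bump functions that are flat outside a small set}

\begin{lemma}\label{lem:bump}
Assume (A1) and let $q>D(X)$. There are $\delta>0$ and $C_1<\infty$ with the following property. For every ball $B=B(x,r)$ there is a $4$-Lipschitz function $f_B:X\to[0,r]$, equal to $r$ on $B$ and to $0$ outside $2B$, such that for $0<t\le r$ every $t$-separated subset of
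\begin{align}\label{eq:steep}
\big\{y\in X:\ \Lip\big(f_B;B(y,4t)\big)>C_1(t/r)^\delta\big\}
\end{align}
has at most $C_1(r/t)^q$ points.
\end{lemma}

\begin{proof}
\textit{Step 1: weights.} Fix $q_1\in(D(X),q)$ and an integer $n\ge2$, to be chosen below. Put $r_i=rn^{-i}$ and $\cN_0=\{x\}$, and let $\cN_i$ be an $r_i$-net of $X$ for $i\ge1$. For $z\in\cN_i$, let $\pi_{i,z}$ satisfy \eqref{eq:H} with $h=H(n)+1$ for all $(n,r_{i+1})$-geodesics in $B(z,3r_i)$. Define
$$
k_i(z,z')=c\,\big[\pi_{i,z}(B(z',2r_{i+1}))+n^{-\kappa}\big],\qquad z'\in\cN_{i+1}\cap B(z,4r_i),
$$
and $k_i(z,z')=0$ for other $z'\in\cN_{i+1}$. By (A1) we can choose $c>0$, independent of $n$, so that $\sum_{z'}k_i(z,z')\le1$. Now fix $n$ with
\begin{align}\label{eq:n}
H(n)+1+\log(1/c)\le q_1\log n-1 .
\end{align}
There is $\Xi=\Xi(n)$ with $|\log(n^{q_1}k_i(z,z'))|\le\Xi$ whenever $k_i(z,z')>0$. Fix $\theta>0$ with $e^{\theta\Xi}\le1+1/n$ and $\theta\Xi^2\le1$.

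Let $w_0=\delta_x$ and $w_{i+1}(z')=\sum_zw_i(z)k_i(z,z')$. Each $w_i$ is a measure on $\cN_i$ of mass at most one. For $u\ne v$ put
$$
a(u,v)=1\wedge\min_{i:\ r_i>d(u,v)}\Big[n^{q_1i}\,w_i\big(B(u,3r_i)\cup B(v,3r_i)\big)\Big]^\theta ,
$$
where an empty minimum is infinite. We claim that every finite chain $(u_l)$ from $B$ to $X\setminus2B$ satisfies
\begin{align}\label{eq:length}
\sum_la(u_{l-1},u_l)\,d(u_{l-1},u_l)\ge r/4 .
\end{align}

\textit{Step 2: subdividing a chain.} Embed $X$ isometrically in a normed space. Let $\gamma$ be the polygonal path with vertices $u_l$, parametrized by arc length. An \emph{arc of depth $i$} is a parameter interval $[\alpha,\beta]$ such that $\beta$ is the first time after $\alpha$ with $\|\gamma(\beta)-\gamma(\alpha)\|=r_i$. The root is the arc of depth $0$ that starts at time $0$.

The children of an arc of depth $i$ are the consecutive arcs of depth $i+1$ that fit into it, starting from its left end. The remaining piece has displacement less than $r_{i+1}$, so there are at least $n$ children. If there are exactly $n$, the triangle inequality shows that their starting points $y_1,\dots,y_n$ satisfy
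\begin{align}\label{eq:straight}
(|j-j'|-1)\,r_{i+1}\le\|y_j-y_{j'}\|\le|j-j'|\,r_{i+1}.
\end{align}

Call an arc \emph{alive} if it contains the parameter of a vertex, and \emph{dead} otherwise. On each alive arc of depth $i\ge1$, mark one vertex, and choose a label $z\in\cN_i$ within $r_i$ of it. The root is alive and has label $x$. The image of an alive arc of depth $i$ lies within $3r_i$ of its label. Hence the label of each alive child lies within $4r_i$ of it.

\textit{Step 3: a supermartingale.} Start at the root and pass repeatedly to a uniformly chosen child, until a dead arc is reached. This happens almost surely. Indeed, the number of alive arcs of depth $i$ is at most twice the number of vertices, and each is visited with probability at most $n^{-i}$. Let $z_l$ and $m_l$ be the label and the number of children of the arc visited at depth $l$. Put
$$
V_i=\prod_{l<i}\frac n{m_l}\,e^{\theta\xi_l},\qquad\xi_l=-\log\big(n^{q_1}k_l(z_l,z_{l+1})\big),
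$$
as long as the arc of depth $i$ is alive, and $V_i=0$ afterwards. Given an alive arc of depth $i$, the conditional mean of $V_{i+1}/V_i$ is at most one in each of three cases.
\begin{itemize}
\item If $m_i>n$, it is at most $e^{\theta\Xi}\,n/(n+1)\le1$.
\item If $m_i=n$ and some child is dead, it is at most $(1-1/n)e^{\theta\Xi}\le1$.
\item If $m_i=n$ and all children are alive, their marked vertices form an $(n,r_{i+1})$-geodesic in $B(z_i,3r_i)$, by \eqref{eq:straight}. By \eqref{eq:H} and \eqref{eq:n}, the conditional mean of $\xi_i$ is at most $-1$. That of $e^{\theta\xi_i}$ is therefore at most $1-\theta+\theta^2\Xi^2\le1$.
\end{itemize}
So $(V_i)$ is a nonnegative supermartingale with $V_0=1$, and $\sup_iV_i\le2$ with probability at least $1/2$.

Consider a dead arc, of depth $\tau$, that is reached along a path with $\sup_iV_i\le2$. It lies inside one edge $(u,v)$ of the chain and has length $r_\tau\le d(u,v)$. Its ancestor of depth $i<\tau$ is alive and so contains an endpoint of this edge. Hence $z_i\in B(u,3r_i)\cup B(v,3r_i)$. Since $w_i(z_i)\ge\prod_{l<i}k_l(z_l,z_{l+1})$, the probability of reaching the arc is
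$$
n^{-\tau}\prod_{l<\tau}\frac n{m_l}\le n^{-\tau}\min_{i<\tau}\prod_{l<i}\frac n{m_l}\le2n^{-\tau}\min_{i<\tau}\big[n^{q_1i}w_i(z_i)\big]^\theta\le2\,a(u,v)\,\frac{r_\tau}r .
$$
These dead arcs do not overlap, and their probabilities add up to at least $1/2$. This proves \eqref{eq:length}.

\textit{Step 4: the function.} Let $\rho(y)$ be the infimum of the sum in \eqref{eq:length} over chains from $B$ to $y$, and put $f_B=(r-4\rho)_+$. Then $f_B=r$ on $B$, $f_B=0$ outside $2B$, and $|f_B(u)-f_B(v)|\le4a(u,v)d(u,v)$.

Let $\delta=\theta(q-q_1)$. For $t\ge r/8$ the set \eqref{eq:steep} is empty if $C_1$ is large. For $t<r/8$, take the largest $i$ with $r_i>8t$, so that $r_i\le8nt$. If $w_i(B(y,4r_i))\le n^{-qi}$, then
$$
\Lip\big(f_B;B(y,4t)\big)\le4n^{-\delta i}\le C_1(t/r)^\delta .
$$
The balls $B(y,4r_i)$ around $t$-separated points have bounded overlap. So at most $Cn^{qi}\le C_1(r/t)^q$ of them have $w_i$-mass above $n^{-qi}$.
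\end{proof}

\subsection{Proof of Theorem \ref{thm:general} and Corollary \ref{cor:bounded}}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix $q\in(D(X),p)$ and take the functions $f_B$ from Lemma~\ref{lem:bump}. Let $T$ be finite with at least two points, and let $\mu$ maximize $F$. For $B\in\cB$ and $j\ge1$, at most $C_2$ balls $B'\in\cB$ of radius $2^jr_B$ satisfy $2B'\cap4B\ne\emptyset$. Put $\Lambda=C_1C_2\sum_{j\ge1}2^{-\delta j}$.

We build a family $\cF$ by going through the radii in decreasing order. A good ball $B$ is put into $\cF$ if
\begin{align}\label{eq:select}
\sum_{B'\in\cF,\ r_{B'}>r_B}\Lip(f_{B'};4B)\le\Lambda .
\end{align}

\textit{The slopes stay bounded.} We claim that
\begin{align}\label{eq:slopes}
\sum_{B\in\cF}|f_B(u)-f_B(v)|\lesssim d(u,v),\qquad u,v\in X .
\end{align}
For each radius, only boundedly many terms are nonzero. Since $0\le f_B\le r_B$, the balls with $r_B<d(u,v)$ contribute $\lesssim d(u,v)$. Among the other balls with a nonzero term, if there are any, let $B$ have the smallest radius. Then $u,v\in3B$. The larger balls contribute at most $\Lambda d(u,v)$ by \eqref{eq:select}, and those of radius $r_B$ contribute $\lesssim d(u,v)$.

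\textit{Enough balls are selected.} Let $B\notin\cF$ be good. By the choice of $\Lambda$, there are $j\ge1$ and $B'\in\cF$ with $r_{B'}=2^jr_B$ and $\Lip(f_{B'};4B)>C_12^{-\delta j}$. Assign $B$ to one such pair $(B',j)$. By Lemma~\ref{lem:bump}, the number $N$ of balls assigned to a given pair is at most $C_12^{qj}$. They lie in $5B'$ and have bounded overlap. As $B'$ is good, their masses add up to at most $C\mu(B')$. Concavity and \eqref{eq:psi} give
$$
\sum_{B\text{ assigned to }(B',j)}b(B)\le2^{-j}r_{B'}\,N\psi\big(C\mu(B')/N\big)\lesssim2^{-j(1-q/p)}\,b(B').
$$
We sum over $j$ and $B'$ and use Lemma~\ref{lem:F}(a) to obtain $\sum_{B\in\cF}b(B)\gtrsim F(\mu)$.

\textit{The process.} On the probability space $(T,\mu)$ define
\begin{align}\label{eq:process}
Z_u(\omega)=\sum_{B\in\cF}\Phi^{-1}\big(1/\mu(B)\big)\one_B(\omega)\,f_B(u),\qquad u\in X .
\end{align}
Each variable $\Phi^{-1}(1/\mu(B))\one_B$ has norm one. Hence $\|Z_u-Z_v\|_\Phi\lesssim d(u,v)$ by \eqref{eq:slopes}, and $\E Z_u\le\|Z_u\|_\Phi\lesssim\diam T$. The variable $\zeta(\omega)=Z_\omega(\omega)$ has mean $\sum_{B\in\cF}b(B)$. Fix $t_0\in T$. By Lemma~\ref{lem:F}(b),
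$$
M_\Phi(T)\lesssim F(\mu)\lesssim\E\zeta\le\E\max_{t\in T}|Z_t-Z_{t_0}|+\E Z_{t_0}\lesssim S_\Phi(T)+\diam T .
$$
Finally $\diam T\le S_\Phi(T)$, because distance functions are admissible deterministic processes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounded}]
If $M_\Phi(T)<\infty$, use \eqref{eq:bednorz}. Otherwise, let $T_n$ be increasing finite sets with dense union in $T$. Suppose that probability measures $m_n$ on $T_n$ converge weakly to $m$ along a subsequence, and that $T_n\ni t_n\to t$. Then $m(B(t,2\varepsilon))\ge\limsup m_n(B(t_n,\varepsilon))$ along that subsequence. Fatou's lemma gives $M_\Phi(T)\le2\liminf M_\Phi(T_n)$. We may therefore assume that $M_\Phi(T_n)\ge4^n$.

Let $Z^{(n)}\ge0$ be independent processes given by \eqref{eq:process} for the sets $T_n$. In that construction $\E\zeta\gtrsim F(\mu)$, while $\zeta\le p'F(\mu)$ by Lemma~\ref{lem:F}(b). Hence $\max_{T_n}Z^{(n)}\ge c4^n$ with probability at least $c$, for some $c>0$. A constant multiple of $\sum_n2^{-n}Z^{(n)}$ is admissible. By the Borel--Cantelli lemma it is almost surely unbounded on the countable set $\bigcup_nT_n$, and so is any separable modification.
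\end{proof}

\subsection{Auxiliary results for Theorem \ref{thm:main}}

\subsubsection{Geodesics in a uniformly convex space}

\begin{lemma}\label{lem:convex}
Assume (A1) and (A3). If $N(\varepsilon)\le\varepsilon^{-q}$ for some $q>0$ and $\varepsilon\in(0,1)$, then $D(X)\le q$.
\end{lemma}

\begin{proof}
Constants may depend on $\varepsilon$. Rescale so that $s=1$, and let $x_1,\dots,x_n$ be an $(n,1)$-geodesic in $B(x,3n)$, with $n$ large. Let $e$ be the unit vector in the direction of $x_n-x_1$, and let $\varphi$ be a functional of norm one with $\varphi(e)=1$. For $i<k$ we have $\|x_k-x_i\|\le k-i+3$ and
$$
\varphi(x_k-x_i)=\|x_n-x_1\|-\varphi(x_i-x_1)-\varphi(x_n-x_k)\ge k-i-9 .
$$
Thus $z=(x_k-x_i)/(k-i+3)$ satisfies $\|z\|\le1$ and $\|z+e\|\ge2-12/(k-i+3)$. By uniform convexity, $\|z-e\|\to0$ uniformly as $k-i\to\infty$. Therefore
\begin{align}\label{eq:parallel}
\|x_k-x_i-(k-i)e\|\le\varepsilon(k-i)/4+C .
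\end{align}

We have $\|x_n-x_1\|\ge n/2$. Approximating $x_1$ and $x_n$ by points of a net of $B(x,3n)$, we find a set $\mathcal E$ of boundedly many unit vectors, independent of the geodesic, that contains a vector within $\varepsilon/4$ of each of $\pm e$. By \eqref{eq:parallel}, every $x_i$ then lies in one of the sets
$$
W_{e'}=\big\{y\in B(x,3n):\ \dist(y+te',X)\le\varepsilon t/2+C'\ \text{ for }0\le t\le n/3\big\},\qquad e'\in\mathcal E .
$$
Let $2C'/\varepsilon\le r\le n/3$. By the definition of $N(\varepsilon)$, the part of $W_{e'}$ in any ball of radius $r$ is covered by $N(\varepsilon)$ balls of radius $\varepsilon r$. Iterating this, and using (A1) at the first and last scale, we cover $\bigcup_{e'}W_{e'}$ by $\lesssim n^q$ unit balls. The uniform measure on their centers shows that $H(n)\le q\log n+O(1)$.
\end{proof}

\subsubsection{Finding many comparable scales}

Let $Y$ be a finite $1$-separated doubling space with $\diam Y\le2^n$. Put $Y_0=Y$. For $1\le j\le n$, let $Y_j$ be a $2^j$-net of $Y_{j-1}$, and give each point of $Y_{j-1}$ a nearest point of $Y_j$ as its parent. A \emph{cell of height $j$} is the set of descendants in $Y$ of a point of $Y_j$. It lies within $2^{j+1}$ of that point. We regard cells of different heights as distinct. They form a tree in which every cell has at most $\beta$ children, where $\beta$ depends only on the doubling constant.

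A cell $R$ of height $j$ has weight $v(R)=2^{j(p-1)}$, and the weight of a family of cells is the sum of their weights. For a cell $R_*$ and a nonempty $V\subset R_*$, the \emph{subtree} $\cT=\cT(R_*,V)$ consists of $R_*$ and those of its descendants that meet $V$. Let $P(\cT)$ be the largest weight of an antichain in $\cT$. It is the larger of $v(R_*)$ and the sum of the corresponding quantities for the children of $R_*$. By induction on the height, there is a measure $w$ on $V$ with
\begin{align}\label{eq:w}
w(V)=P(\cT),\qquad w(R)\ge v(R)\quad\text{for all }R\in\cT .
\end{align}

\begin{lemma}\label{lem:tree}
Let $K\ge1$. Suppose that $v(\cT)\le KP(\cT)$ for all subtrees with root of height at most $h$. Then every cell of height $h$ has at most $C(1-\eta)^h2^{h(p-1)}$ points, where $C$ and $\eta>0$ depend only on $K$ and $\beta$.
\end{lemma}

\begin{proof}
Let $R_*$ have height at most $h$, and let $\mathcal A$ be a nonempty antichain among $R_*$ and its descendants. Write $a(R)$ for the weight of the members of $\mathcal A$ that equal $R$ or descend from it. We first show that
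\begin{align}\label{eq:antichain}
a(R_*)\le A\,v(R_*),\qquad A=e^{\beta(\beta+1)K}.
\end{align}

Give $R_*$ the mass $u(R_*)=v(R_*)$, and pass it down until it reaches $\mathcal A$, by the following rule. A cell $R\notin\mathcal A$ with positive mass offers $u(R)a(R')/a(R)$ to each child $R'$. Let $R^+$ be a child with the largest offer, say $o$. Every other child whose offer is less than its weight hands that offer to $R^+$.

Each cell with positive mass then has $u\ge v$. For $R^+$ this holds because either a sibling has kept an offer, so that $o\ge v(R^+)$, or $R^+$ receives all of $u(R)\ge v(R)$.

Let $\sigma$ be the total handed to $R^+$, so that $\sigma\le\beta\min\{o,v(R)\}$. Replacing $R$ by its children of positive mass lowers the sum $\sum u\log(a/u)$ by
$$
(o+\sigma)\log(1+\sigma/o)\le(1+\beta)\sigma\le\beta(\beta+1)\,v(R).
$$
At the end this sum is at most zero, since $a=v\le u$ on the members of $\mathcal A$ that are reached.

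Choose one point in each of these members and place its mass there. Let $V$ be the set of these points. The subtree $\cT=\cT(R_*,V)$ contains every cell that was reached, and each of its cells has mass at least its weight. Hence $P(\cT)\le v(R_*)$, and
$$
v(R_*)\log\frac{a(R_*)}{v(R_*)}\le\beta(\beta+1)\,v(\cT)\le\beta(\beta+1)K\,v(R_*).
$$
This proves \eqref{eq:antichain}.

Applying the hypothesis with $V=R_*$, we see that $R_*$ and all its descendants have total weight at most $KA\,v(R_*)$. Now fix a cell of height $h$, and let $s_j$ be the weight of the cells of height $j$ in its full subtree. Then $s_0+\dots+s_j\le KAs_j$, and so
$$
s_0+\dots+s_{j-1}\le\Big(1-\frac1{KA}\Big)(s_0+\dots+s_j),\qquad1\le j\le h .
$$
The number of points in the cell is $s_0\le(1-1/(KA))^h\,KA\,2^{h(p-1)}$.
\end{proof}

\subsubsection{Chaining along a cylinder}

\begin{lemma}\label{lem:cylinder}
Let $L=2^\ell\ge2$. Suppose that $\cT=\cT(R_*,V)$ has root of height $J$ and satisfies $v(\cT)\ge L^pP(\cT)$. Give $T=\{1,\dots,L2^J\}\times V$ the maximum metric. Then
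$$
M_p(T)\gtrsim L^{1/p}\,S_p(T),
$$
with a constant that depends only on $p$ and the doubling constant of $Y$.
\end{lemma}

\begin{proof}
Write $P=P(\cT)$, and let
$$
G=\max_\mu\sum_{R\in\cT}v(R)^{1/p}\mu(R)^{1/p'},
$$
the maximum being over probability measures on $V$. Taking $\mu=w/P$ from \eqref{eq:w} gives
\begin{align}\label{eq:G}
G\ge P^{-1/p'}v(\cT)\ge L^pP^{1/p}\ge L\,2^{J/p'} .
\end{align}

\textit{Lower bound for $M_p$.} Take the product of the uniform law on $\{1,\dots,L2^J\}$ with a maximizing $\mu$. Consider the boxes $I\times R$, where $I$ is a dyadic interval of length $2^j$ and $R\in\cT$ has height $j$. A ball of radius $2^j$ meets boundedly many of them. Subadditivity and Lemma~\ref{lem:F}(c) give
$$
M_p(T)\gtrsim\sum_{j=0}^J2^j(L2^{J-j})^{1/p}\sum_{R\text{ of height }j}\mu(R)^{1/p'}=(L2^J)^{1/p}\,G .
$$

\textit{Upper bound for $S_p$.} It remains to show that $S_p(T)\lesssim2^{J/p}G$. Let $Z$ be admissible and fix $t_0\in T$. Let $\tau=(u,y)$ be a random point that maximizes $|Z_t-Z_{t_0}|$. From now on $\mu$ is the law of $y$, and $\nu=(\mu+w/P)/2$. Give $T$ the product of counting measure and $\nu$, and write $Z[I,R]$ for the average of $Z$ over $I\times R$.

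Let $I_j$ be the dyadic interval of length $L2^j$ that contains $u$, and let $R_j$ be the cell of height $j$ that contains $y$. We use the chain
$$
Z_\tau\to Z[I_0,R_0]\to Z[I_0,R_1]\to Z[I_1,R_1]\to\dots\to Z[I_J,R_J]\to Z_{t_0}.
$$
The last average is over all of $T$. The last step therefore has mean size at most $\diam T\lesssim L2^J$, which is at most $2^{J/p}G$ by \eqref{eq:G}.

Next consider the steps that enlarge the cell. For fixed $I$ and a fixed cell $R$ of height $j$ with parent $\hat R$, we have $\|Z[I,R]-Z[I,\hat R]\|_p\lesssim2^j$. There are $2^{J-j}$ intervals of length $L2^j$. By H\"older's inequality, these steps have total mean size
$$
\lesssim\sum_j2^j\sum_{I,R}\mathbb P(\tau\in I\times R)^{1/p'}\le\sum_j2^j\,2^{(J-j)/p}\sum_R\mu(R)^{1/p'}\le2^{J/p}G .
$$

Finally consider the steps that enlarge the interval, including the first step. Put $g(u',y')=|Z_{(u'+1,y')}-Z_{(u',y')}|$, with $g=0$ for $u'=L2^J$. The sizes of these steps add up to at most
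$$
\int_Tg\,k,\qquad\text{where}\quad k=\sum_{j=0}^J\frac{\one_{I_j\times R_j}}{\nu(R_j)} .
$$
Admissibility gives $\E\int g^p\le L2^J$. On the set where $I_j\times R_j$ is the first box to contain the point, H\"older's inequality gives $k^{p'}\lesssim\sum_{i\ge j}2^{(i-j)/2}\nu(R_i)^{-p'}$. This set has measure at most $L2^j\nu(R_i)$ for every $i\ge j$. Summing over $j$, we get
$$
\int_Tk^{p'}\lesssim L\sum_i2^i\nu(R_i)^{1-p'}=L\sum_ih(R_i)^{p'},\qquad h(R)=\Big(\frac{v(R)}{\nu(R)}\Big)^{1/p}.
$$
By \eqref{eq:w} and \eqref{eq:G}, $h\le(2P)^{1/p}\le2L^{-p}G$. Since $\nu\ge\mu/2$, also $\sum_R\mu(R)h(R)\le2G$. Hence $\E\int k^{p'}\lesssim L\,(L^{-p}G)^{p'-1}G=L^{1-p'}G^{p'}$, and
$$
\E\int_Tg\,k\lesssim(L2^J)^{1/p}\,L^{-1/p}G=2^{J/p}G .
$$
Adding the three bounds completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Clearly (iii) implies (iv), and (ii) implies (i). If (iv) holds, Lemma~\ref{lem:convex} gives $D(X)<p$, and Theorem~\ref{thm:general} gives (ii). It remains to show that (i) fails when $p\le\Delta(X)$.

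Take $\varepsilon=2^{-n-6}$, and choose $A$, $r$ and $e$ that attain $N(\varepsilon)\ge2^{np-o(n)}$. Rescale so that $r=2^{n+1}$ and $\varepsilon r=1/32$. By (A1), after losing a constant factor in $|A|$ and translating, we may assume that $0\in A$ and $\diam A\le2^{n-1}$.

Let $\varphi$ be a functional of norm one with $\varphi(e)=1$. Let $Y$ be a $1$-net of the set $\{x-\varphi(x)e:x\in A\}\subset\ker\varphi$. Then $\diam Y\le2^n$. The points of $A$ that project to within distance $1$ of a given $y\in Y$ lie within distance $1$ of a segment of length $2^n$. By (A1) there are $\lesssim2^n$ of them. Therefore
\begin{align}\label{eq:Y}
|Y|\ge2^{n(p-1)-o(n)} .
\end{align}

For $y\in Y$ and $1\le u\le2^n$, the point $y+(2^{n-1}+u)e$ has the form $x+te$ with $x\in A$ and $0\le t\le r$. Choose a point of $X$ within $1/16$ of it. For $z\in\ker\varphi$ and $t\in\R$, the norm $\|z+te\|$ is within a factor $2$ of $\max\{\|z\|,|t|\}$. We have thus embedded $\{1,\dots,2^n\}\times Y$, with the maximum metric, in $X$ with bi-Lipschitz constant $3$. In particular, $Y$ is doubling with a constant independent of $n$.

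Fix $L=2^\ell$. Some cell of height $h=n-\ell$ has at least $\beta^{-\ell}|Y|$ points. By \eqref{eq:Y}, the conclusion of Lemma~\ref{lem:tree} with $K=L^p$ fails for large $n$. So there is a subtree with root of height $J\le n-\ell$ and $v(\cT)>L^pP(\cT)$. Lemma~\ref{lem:cylinder} gives $T\subset\{1,\dots,2^n\}\times Y$ with $M_p(T)\gtrsim L^{1/p}S_p(T)$. As $L$ is arbitrary, $\MM(p)$ fails.
\end{proof}

\subsection{Proof of Theorem \ref{thm:conformal}}

\begin{proof}[Proof of sufficiency]
By Theorem~\ref{thm:general} it is enough to show that $D(X)<Q$. Let $f$ be a quasisymmetric map from $X$ onto a $Q_1$-regular space, where $Q_1<Q$. As is usual in this subject (see \citealp{hei}), we use diameters of images as weights. Put $\sigma(y,t)=\diam f(B(y,t))$. Regular spaces are uniformly perfect, so quasisymmetry has two consequences. First, $\sigma(y,t)\asymp\sigma(y',t')$ whenever $t\asymp t'$ and $d(y,y')\lesssim t$. Second, $f(B(y,t))$ contains a ball of radius $c\,\sigma(y,t)$.

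Let $n$ be large; the constants below do not depend on $n$. Put $\rho_t(y)=\sigma(y,4t)/\sigma(y,nt)\le1$. For an $(n,t)$-geodesic and every $k$, we have $\sum_i\sigma(x_i,4t)\ge d'(f(x_1),f(x_n))\gtrsim\sigma(x_k,nt)$. Hence, for some $c_0>0$,
\begin{align}\label{eq:rho}
\sum_{i=1}^n\rho_t(x_i)\ge c_0 .
\end{align}

Fix $j\ge1$, $s>0$ and $x\in X$, and put $t_l=n^ls$. We may assume that $t_j\lesssim\diam X$, since otherwise there is no $(n^j,s)$-geodesic. By Lemma~\ref{lem:cited}(d) there are nested partitions $\mathcal P_0,\dots,\mathcal P_j$ such that the cells of $\mathcal P_l$ have diameter at most $t_l$ and contain balls of radius $ct_l$. Let $\bar\rho_l$ be constant on each cell of $\mathcal P_l$, and equal there to the supremum of $\rho_{t_l}$.

The cells $R\in\mathcal P_l$ inside a given cell $U\in\mathcal P_{l+1}$ have disjoint images. Comparing volumes in the image space gives $\sum_R\bar\rho_l(R)^{Q_1}\lesssim1$. Since $\bar\rho_l\le1$, the same holds with $Q_2=\max\{Q_1,1\}<Q$ in place of $Q_1$. By Jensen's inequality, the $\lambda$-average of $\bar\rho_l$ over $U$ is at most $\alpha_n=Cn^{-Q/Q_2}=o(1/n)$.

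Let $\pi$ be the probability measure proportional to $\prod_{l<j}(1+\bar\rho_l)\,d\lambda$ on the union of the cells of $\mathcal P_j$ that meet $B(x,3t_j)$. Integrating out the factors in the order $l=0,1,\dots$ shows that the normalizing constant is $\lesssim(1+\alpha_n)^jt_j^Q$. Therefore
$$
\pi(B(y,s))\gtrsim n^{-jQ}(1+\alpha_n)^{-j}\prod_{l<j}\big(1+\rho_{t_l}(y)\big),\qquad y\in B(x,3t_j).
$$
For each $l<j$, the indices of an $(n^j,s)$-geodesic split into progressions with $n$ terms and difference $n^l$. Each progression is an $(n,t_l)$-geodesic. By \eqref{eq:rho} and $\log(1+\rho)\ge\rho/2$,
$$
H(n^j)\le j\Big(Q\log n+\alpha_n-\frac{c_0}{2n}\Big)+C .
$$
Fixing $n$ large and letting $j\to\infty$ gives $D(X)<Q$.
\end{proof}

\begin{proof}[Proof of necessity]
Suppose that the Ahlfors regular conformal dimension is $Q$. Let $W$ be the weak tangent from Lemma~\ref{lem:cited}(a), with regular measure $\lambda$, and put $Q'=Q/(Q-1)$. It suffices to disprove $\MM(Q)$ in $W$.

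\textit{Step 1: a random curve.} This step is the duality between modulus and measures on curves \citep{ads}. Fix $o\in W$. Let $\Gamma_k$ be the compact set of $k$-Lipschitz curves $\gamma:[0,1]\to B(o,k)$ with $d(\gamma(0),\gamma(1))\ge1/k$. Every nonconstant rectifiable curve has a reparametrized subcurve in some $\Gamma_k$. So some $\Gamma=\Gamma_k$ has positive modulus. Write $B_0=B(o,k)$.

Since $\Gamma$ is closed under reparametrization to constant speed, $\inf_{\gamma\in\Gamma}\int_0^1\phi(\gamma(u))\,du\le C\|\phi\|_{L^Q(\lambda)}$ for every continuous $\phi\ge0$ on $B_0$. By the minimax theorem, there is a probability measure on $\Gamma$ under which the mean of this integral obeys the same bound for all such $\phi$. Let $m$ be its product with Lebesgue measure on $[0,1]$, and put $e(\gamma,u)=\gamma(u)$. The image of $m$ under $e$ is then $g\lambda$ for some $g\in L^{Q'}(\lambda)$. We rescale so that the curves are $1$-Lipschitz.

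By Lemma~\ref{lem:cited}(c) and Egorov's theorem, there are $c_1>0$ and $A\subset\Gamma\times[0,1-c_1]$ with $m(A)>0$ such that the following holds. For every $L$ there is $r_L\in(0,c_1]$ with
\begin{align}\label{eq:speed}
d\big(\gamma(u+v),\gamma(u+v')\big)\ge c_1|v-v'|-r/L,\qquad(\gamma,u)\in A,\quad0\le v,v'\le r\le r_L .
\end{align}
By Lebesgue's differentiation theorem, there is $W_0\subset B_0$ with $\lambda(W_0)>0$ such that, for $y\in W_0$ and $0<r\le2$,
\begin{align}\label{eq:density}
m\big(A\cap e^{-1}B(y,r)\big)\gtrsim r^Q,\qquad\int_{B(y,r)}g^{Q'}d\lambda\lesssim r^Q .
\end{align}
By H\"older's inequality, every $z\in W$ and $s>0$ then satisfy
\begin{align}\label{eq:cell}
\int_{B(y,r)\cap B(z,s)}g\,d\lambda\lesssim r^{Q-1}s .
\end{align}
The constants below may depend on these objects, but not on the integers $K$ and $L=2^\ell$.

\textit{Step 2: the index set.} Let $h=2^{-K}$ and let $T$ be an $h$-net of $W_0$. Then $|T|\gtrsim h^{-Q}$, so the uniform law on $T$ gives mass $\lesssim r^Q$ to balls of radius $r\ge h$. Each dyadic radius between $h$ and $\diam T$ contributes $\gtrsim1$ to $F$. By Lemma~\ref{lem:F}(c), $M_Q(T)\gtrsim K$ for large $K$.

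Let $Z$ be admissible on $T$. After subtracting one of its values, we extend it by Lemma~\ref{lem:cited}(b) so that $\|Z_z-Z_{z'}\|_Q\lesssim d(z,z')$ on $W$. For $0\le l\le K$, let $\cN_l$ be a $2^{-l}$-net of $B_0$, with $\cN_K\supset T$. Let $\pi_l:B_0\to\cN_l$ be a Borel nearest point map. Put $f_l(y)=Z_{\pi_l(y)}$ and $f=f_K$, so that $f=Z$ on $T$.

Let $U_l$ be the $\ell^Q$-norm of the family of increments $Z_z-Z_{z'}$ with $z\in\cN_l$, $z'\in\cN_l\cup\cN_{l-1}$ and $d(z,z')\le4\cdot2^{-l}$. There are $\lesssim2^{lQ}$ such pairs, so $\E U_l\lesssim1$. For $y\in T$, $k\ge1$ and a probability measure $\sigma$ on $B_0\cap B(y,2^{1-k})$, Jensen's inequality applied to each $f_l-f_{l-1}$ gives
\begin{align}\label{eq:average}
\Big|\int f\,d\sigma-f_k(y)\Big|\le U_k+\sum_{l=k+1}^KU_l\,\max_{z\in\cN_l}\sigma(\pi_l^{-1}z)^{1/Q} .
\end{align}

\textit{Step 3: crossing $\ell$ scales at once.} Let $y\in T$ and $r=2^{-k}\le r_L$, with $k\ge1$ and $k+\ell\le K$. Draw $(\gamma,u)$ from $m$ conditioned on $A\cap e^{-1}B(y,r/L)$. Independently, draw $v$ uniformly from $\{h,2h,\dots,r\}$. Let $\sigma_0$ and $\sigma_1$ be the laws of $\gamma(u)$ and $\gamma(u+v)$. They are carried by $B(y,r/L)$ and $B(y,2r)$, respectively. By \eqref{eq:density} and the translation invariance of Lebesgue measure, both are $\lesssim(L/r)^Qg\lambda$. Using \eqref{eq:cell}, and also \eqref{eq:speed} for $\sigma_1$, we obtain
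$$
\sigma_0(\pi_l^{-1}z)\lesssim2^{k+\ell-l},\qquad\sigma_1(\pi_l^{-1}z)\lesssim\min\big\{2^{k-l}+L^{-1},\ L^Q2^{k-l}\big\}.
$$
The $Q$th roots of the first bound have a bounded sum over $l>k+\ell$. Those of the second have sum $\lesssim1+\ell L^{-1/Q}\lesssim1$ over $l>k$.

Put $\chi(\gamma,u)=|f(\gamma(u+h))-f(\gamma(u))|/h$ for $u\le1-h$, and $\chi=0$ otherwise. Then $\E\int\chi^Q\,dm\lesssim1$. Summing at most $r/h$ increments along the curve gives
$$
\Big|\int f\,d\sigma_1-\int f\,d\sigma_0\Big|\lesssim L^Qr^{1-Q}\int_{e^{-1}B(y,2r)}\chi\,dm .
$$
We apply \eqref{eq:average} to $\sigma_0$ at level $k+\ell$ and to $\sigma_1$ at level $k$. This yields a random variable $\Theta_k\ge0$, the same for all $y$, with $\E\Theta_k\lesssim1$ and
\begin{align}\label{eq:block}
|f_{k+\ell}(y)-f_k(y)|\le\Theta_k+CL^Q\,2^{k(Q-1)}\int_{e^{-1}B(y,2^{1-k})}\chi\,dm .
\end{align}

\textit{Step 4: summation.} Fix $k_0\ge1$ with $2^{-k_0}\le r_L$, and let $K-k_0$ be a multiple of $\ell$. Sum \eqref{eq:block} over $k=k_0,k_0+\ell,\dots,K-\ell$. At each point, the function $\sum_k2^{k(Q-1)}\one_{B(y,2^{1-k})}$ is comparable to its largest term. By \eqref{eq:cell}, the integral of its $Q'$th power against $g\lambda$ is therefore
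$$
\lesssim\sum_k2^{kQ}\int_{B(y,2^{1-k})}g\,d\lambda\lesssim K .
$$
By H\"older's inequality, the integral terms in \eqref{eq:block} add up to $\lesssim L^QK^{1/Q'}\|\chi\|_{L^Q(m)}$, uniformly in $y$. The mean oscillation of $f_{k_0}$ is at most a constant $C_L$ that does not depend on $K$. Altogether,
$$
S_Q(T)\lesssim K/\ell+L^QK^{1/Q'}+C_L,\qquad M_Q(T)\gtrsim K .
$$
Letting $K\to\infty$ and then $\ell\to\infty$ shows that $\MM(Q)$ fails.
\end{proof}

\end{document}
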